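\documentclass[10pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{si}[thm]{Situation}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ot}{\otimes}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\cx}{cx}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\spec}{Spec}

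\begin{document}
\title[Brill--Noether non-existence in rank two]{A Brill--Noether Non-existence Theorem in Rank Two for Arbitrary Determinant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every semi-stable rank two vector bundle $E$ on a general curve of genus $g$ satisfies $h^0(E)\,h^1(E)\le 8g-4$. There is no restriction on the degree, the determinant, the genus or the characteristic. In degree $2g-2$ this lowers the known bound on $h^0(E)$ from about $g/2$ to $\sqrt{8g}$. The coefficient $8$ cannot be replaced by the coefficient $4$ of the naive dimension count, and the Bertram--Feinberg--Mukai Conjecture predicts that it cannot be replaced by any number less than $6$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The Brill--Noether Theorem has an existence half and a non-existence half. The second, due to Griffiths and Harris (\cite{GH}), says that every line bundle $L$ on a general curve of genus $g$ satisfies
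$$h^0(L)\,h^1(L)\le g.$$
It is this half which guarantees that curves with an unexpected linear series form a proper subvariety of $\cM_g$.

For stable bundles of rank two, the same dimension count suggests the inequality $h^0(E)\,h^1(E)\le 4g-3$. This is false. Bertram and Feinberg (\cite{BF}) and Mukai (\cite{Mu}) observed that the bundles with canonical determinant and $k$ sections have the larger expected dimension $3g-3-\binom{k+1}{2}$. Their conjecture predicts that such bundles exist whenever this number is non-negative, so that $h^0h^1=k^2$ should reach about $6g$. Teixidor i Bigas (\cite{T2}) constructed bundles with $k^2\sim4g$, and Zhang (\cite{Zh}) went beyond the naive range, to $k^2\sim\frac{48}{11}g$. Further cases are in \cite{LNP} and \cite{FV}. Osserman (\cite{Os1}) showed that other special determinants also raise the expected dimension.

These examples raise the question of how badly the naive inequality can fail. For the canonical determinant, this is the subject of the Petri theorem of Teixidor i Bigas (\cite{T3}), which is an ingredient in Farkas's recent proof that $\ol{\cM}_{19}$ is of general type (\cite{Fa}). For arbitrary determinant much less is available. The best bound we know of in the literature is Mercat's Conjecture for general curves, studied by Farkas and Ortega (\cite{FO}) and proved by Bakker and Farkas (\cite{BaF}): a semi-stable rank two bundle of degree $d\le2g-2$ with at least four sections satisfies
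$$h^0(E)\le\frac d2+2-\left\lfloor\frac{g-1}{2}\right\rfloor .$$
In degree $2g-2$ this allows $\lfloor g/2\rfloor+2$ sections, whereas the known examples have on the order of $\sqrt g$. The proof uses curves on K3 surfaces, where that number is attained (\cite{Mu}, \cite{Vo}).

In this paper we prove a bound of the correct order of magnitude, with a small explicit constant.

\begin{thm}\label{main}
Let $C$ be a general curve of genus $g\ge1$ over an algebraically closed field of any characteristic. Then every semi-stable rank two vector bundle $E$ on $C$ satisfies
$$h^0(E)\,h^1(E)\le 8g-4.$$
In particular, $h^0(E)\le\sqrt{8g-4}$ whenever $\deg E\le 2g-2$.
\end{thm}

By \cite{Zh}, the optimal coefficient of $g$ is at least $48/11$, and the Bertram--Feinberg--Mukai Conjecture implies that it is at least $6$. We expect $6$ to be the truth, but we have not been able to prove this.

Theorem \ref{main} is a special case of the following rank two counterpart of the pointed Brill--Noether Theorem of Eisenbud and Harris (\cite{EH}).

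\begin{thm}\label{pointed}
Fix $g\ge1$ and $d$, and let $(C,p)$ be a general pointed curve of genus $g$. Let $E$ be a semi-stable rank two bundle of degree $d$ on $C$, and let $V\subset H^0(E)$ have vanishing sequence $a_1\le\dots\le a_k$ at $p$. If $f$ is the number of integers that occur twice in this sequence, then
$$2\sum_j a_j+f+\binom{k+1}{2}-k(d-2g+2)\le 8g-4.$$
\end{thm}

The left hand side is the naive codimension of the locus of bundles with such a space of sections.

Theorem \ref{main} also has consequences for line bundles. In Corollary \ref{mult} we give a criterion for the surjectivity of the multiplication map of any two line bundles on a general curve. One case is the following statement. Bakker and Farkas (\cite{BaF}) expect it for $g\ge15$; it was known for a general pair of pencils (\cite{Vo}).

\begin{cor}\label{pencils}
Let $C$ be a general curve of genus $g=2a+1\ge27$. Then for all $A_1,A_2\in W^1_{a+2}(C)$, the multiplication map
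$$H^0(\omega_C\ot A_1^{-1})\ot H^0(\omega_C\ot A_2^{-1})\to H^0(\omega_C^2\ot A_1^{-1}\ot A_2^{-1})$$
is surjective.
\end{cor}

The proof is an induction on $g$, in which one elliptic curve is split off at a time. It uses limit linear series, as introduced in \cite{EH} and extended to higher rank in \cite{T1}. In rank two, a vanishing sequence does not carry enough information for such an induction: a non-repeated vanishing order also determines a line in the fiber, and the coincidences among these lines matter. Zhang (\cite{Zh}) calls this datum the \emph{configuration} at the point, and uses it to construct bundles. We use it in the opposite direction. We add to the ramification weight a term that measures the coincidences, and show that the sum changes by at most $8$ across an elliptic component.

An elliptic component can destroy arbitrarily many coincidences, so this estimate fails for the limit linear series itself. Our main step is a second degeneration, in which the elliptic curve acquires multiplicative reduction while the rest of the curve stays fixed. This restores all but a bounded number of the coincidences, no matter how the gluing at the node degenerates.

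The paper is organized as follows. Section 2 fixes notation. Section 3 produces a convenient limit of a semi-stable bundle on a curve with two components. Section 4 introduces the invariant on which the induction is run, and Section 5 compares the two sides of the node. Section 6 studies leading terms of sections over a Tate curve. Section 7 contains the induction step. In Section 8 we treat the base case and deduce the results above.

\section{Notations and Convention}
\noindent\textbf{Notation 1\ } Let $E$ be a rank two bundle on a smooth curve $C$, let $p\in C$, and let $u\ne0$ be a rational section of $E$. The first non-zero coefficient of the Laurent expansion of $u$ at $p$ spans a line in $E|_p$, the \emph{leading line} of $u$. The \emph{pole order} of $u$ is $-\ord_p(u)$.
\medskip

\noindent\textbf{Notation 2\ } Let $V$ be a finite-dimensional space of rational sections of $E$. We write $\gr_pV=(G_a)_{a\in\ZZ}$, where $G_a\subset E|_p$ is spanned by the leading lines of the elements of $V$ of order $a$. We write $\gr^pV$ for the same collection indexed by pole order.
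\medskip

\noindent\textbf{Notation 3\ } For a finite family $(\ell_i)$ of lines in a two-dimensional vector space, put
$$\cx(\ell_i)=\sum_{\ell}\min\big(2,\#\{i:\ell_i=\ell\}\big).$$
This number is subadditive under unions of families. It does not increase when members are removed, or when one map is applied to all members.
\medskip

\noindent\textbf{Notation 4\ } Let $F$ be a valued field, and fix a basis of a two-dimensional $F$-vector space. The reduction of a subspace $W$ is denoted $\ol W$. It is a subspace of the same dimension over the residue field. For a vector $y\neq0$, we write $\ol y$ for the reduction of the line it spans.
\medskip

\noindent\textbf{Convention\ } We work over an algebraically closed field $\Bbbk$. The loci of curves that we consider are constructible, and their formation commutes with extension of $\Bbbk$. We therefore assume that $\Bbbk$ is uncountable. A basis is \emph{adapted} to a filtration if every step of the filtration is spanned by a subset of the basis. Any two filtrations of a finite-dimensional space have a common adapted basis.

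\section{Semi-stable Limits over a Curve with Two Components}
A bundle on the generic fiber of a degeneration has many limits. In this section we choose one whose aspects are semi-stable and whose shape at the node is under control.

\begin{si}\label{sit}
Let $F$ be an algebraically closed field, and let $\cC\to\spec F[[t]]$ be a flat projective family of curves with smooth generic fiber $C$. The special fiber is the union of an elliptic curve $X$ and a smooth curve $Y$, meeting at one node $Q$. The completed local ring at $Q$ is
$$\hat\cO=F[[z,w,t]]/(zw-t^n),$$
where $z$ and $w$ restrict to local parameters on $X$ and $Y$ respectively. Finally, $E$ is a semi-stable rank two bundle on $C$ with $\chi(E)\in\{0,1\}$.
\end{si}

We allow finite base changes, so we may assume $n\ge2$. The components define valuations $v_X,v_Y$ with $v_X(t)=v_Y(t)=1$, $v_X(z)=v_Y(w)=0$ and $v_X(w)=v_Y(z)=n$. Note that $z$ and $w$ are units in $\hat\cO[1/t]$.

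\begin{defn}
A \textbf{model} of $E$ is a reflexive extension $\cE$ to $\cC$. Equivalently, it is a choice of a lattice in the generic fiber of $E$ at each of the generic points of $X$ and $Y$.

A \textbf{frame} of a model is a basis $e_1,e_2$ of $E\ot\hat\cO[1/t]$, together with integers $m_1,m_2$, such that $e_1,e_2$ generate the lattice at $X$ and $t^{-m_1}e_1,t^{-m_2}e_2$ generate the lattice at $Y$.

The \textbf{aspect} $E_X$ is the bundle on $X$ which agrees with $\cE$ on $X\setminus Q$ and has the basis $e_1,e_2$ at $Q$. The aspect $E_Y$ is defined in the same way, using the basis $t^{-m_1}e_1,t^{-m_2}e_2$.
\end{defn}

Replacing $e_i$ by $ze_i$ gives another frame. This adds $n$ to $m_i$, lowers $\deg E_X$ by one, and raises $\deg E_Y$ by one. If it is done for both $i$, the aspects become $E_X(-Q)$ and $E_Y(Q)$.

\begin{lem}\label{frames}
Every model $\cE$ has a frame. Let $\cE_0$ be the special fiber of $\cE$. There are exact sequences
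\begin{align*}
0\to E_X(-Q)\to\cE_0\to E_Y\to0&\qquad\text{if }-n<m_1,m_2\le0,\\
0\to E_Y\to\cE_0\to E_X(-Q)\to0&\qquad\text{if }-n\le m_1,m_2<0.
\end{align*}
For every frame, $\chi(E_Y)=\chi(E)+2-\deg E_X$; equivalently, $\deg E_X+\deg E_Y=\deg E$.
\end{lem}
\begin{proof}
The ring $\hat\cO$ is the degree zero part of $F[[z^{1/n},w^{1/n}]]$, graded by $\ZZ/n$. The reflexive pull-back of a reflexive $\hat\cO$-module is graded and free, and its degree zero part is the original module. So the completed stalk of $\cE$ is a sum of two modules of rank one, each of which becomes free after inverting $t$. This gives a frame.

Suppose $-n\le m_i\le0$. By reflexivity, the completed stalk consists of the elements of $E\ot\hat\cO[1/t]$ lying in both lattices, so it equals $\bigoplus_i(z,t^{-m_i})e_i$. Modulo $t$, it has the topological basis
$$z^ae_i\ \ (a\ge1),\qquad w^bt^{-m_i}e_i\ \ (b\ge0).$$
The elements of the first kind vanish generically on $Y$ when $m_i>-n$. Those of the second kind vanish generically on $X$ when $m_i<0$. This gives the two sequences. The formula for $\chi(E_Y)$ follows from the first sequence, and it is preserved by the moves $e_i\mapsto z^{\pm1}e_i$.
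\end{proof}

We use the following form of semi-stable reduction (\cite{Si}, and \cite{La} in arbitrary characteristic). Fix a relatively ample line bundle on $\cC$. After a finite base change, $E$ extends to a sheaf $\cE$, flat over the base, whose special fiber is pure and semi-stable. Such a sheaf has depth two at closed points, so it is a model.

\begin{prop}\label{limit}
After a finite base change, $E$ has a model and a frame such that $E_X$ and $E_Y$ are semi-stable and one of the following holds:
\begin{enumerate}
\item[(A)] $m_1=m_2$ and $\deg E_X=0$;
\item[(B)] $m_1=m_2$ and $\deg E_X=1$;
\item[(C)] $0<m_2-m_1<n$, $\deg E_X=0$, and no degree zero line sub-bundle of $E_X$ has fiber $\langle e_2\rangle$ at $Q$.
\end{enumerate}
\end{prop}
\begin{proof}
\textbf{Step 1.} We first arrange that both aspects are semi-stable, that $|m_1-m_2|<n$, and that $\deg E_X$ is even unless $m_1=m_2$.

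Take a model with $\cE_0$ semi-stable. Since $\chi(\cE_0)=\chi(E)\in\{0,1\}$, a subsheaf of $\cE_0$ supported on one component has $\chi\le0$, and a non-zero pure quotient has $\chi\ge\chi(E)$.

Choose a frame with $-n<m_i\le0$, and let $r$ be the number of $i$ with $m_i=0$. Replacing $e_i$ by $z^{-1}e_i$ for these $i$ gives a second frame, with $-n\le m_i<0$. Write the corresponding sequences of Lemma \ref{frames} as
$$0\to A^-\to\cE_0\to B^+\to0,\qquad0\to B^-\to\cE_0\to A^+\to0,$$
where $A^\pm$ are bundles on $X$ and $B^\pm$ are bundles on $Y$. Then
$$\chi(A^-)\le0,\qquad\chi(B^-)\le0,\qquad\chi(A^-)+\chi(B^-)=\chi(E)-r.$$

If $\chi(A^-)=0$, then $\chi(B^+)=\chi(E)$. The bounds on subsheaves and quotients show that $A^-$ and $B^+$ are semi-stable, and we use the first frame.

If $\chi(A^-)<0=\chi(B^-)$, then $B^-$ and $A^+$ are semi-stable for the same reason, and we use the second frame. Here $\deg A^+=\chi(E)$. If this is odd, then $1-r<0$, so $r=2$ and $m_1=m_2$.

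In the remaining case $\chi(E)=0$, $r=2$ and $\chi(A^+)=\chi(B^+)=1$. In particular, $\cE$ is locally free. If $A^+$ and $B^+$ are both stable, we use the first frame. Otherwise one of them has a quotient line bundle $L$ with $\chi(L)=0$. Put $\cE'=\ker(\cE\to L)$. Its special fiber is an extension of $\ker(\cE_0\to L)$ by $L$, hence is pure and semi-stable. Its reflexive determinant is $(\det\cE)(-X)$ or $(\det\cE)(-Y)$, which is not invertible at $Q$ because $n\ge2$. So $\cE'$ is not locally free, and it falls under one of the two previous cases.

\textbf{Step 2.} Multiply both $e_i$ by one power of $z$, so that $\deg E_X\in\{0,1\}$, and order them so that $m_1\le m_2$. If none of (A), (B), (C) holds, then $0<m_2-m_1<n$, $\deg E_X=0$, and $E_X$ has a degree zero line sub-bundle $L$ generated at $Q$ by $e_2+zh(z)e_1$, with $h\in F[[z]]$.

Replace $e_2$ by this element. Since $v_Y(z)=n>m_2-m_1$, we get a frame with the same aspects. Now replace the lattice at $X$ by the preimage of $L$. The new model has the frame $te_1,e_2$, with integers $m_1+1,m_2$. The aspect $E_Y$ is unchanged. The new aspect on $X$ is an extension of $L$ by $E_X/L$, so it is again semi-stable of degree zero. The difference $m_2-m_1$ has dropped by one, and the process terminates.
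\end{proof}

\section{Configurations and the Corrected Weight}
We now define the quantity which is carried through the induction.

\begin{defn}
A \textbf{profile} is a collection $G=(G_a)_{a\in\ZZ}$ of subspaces of a two-dimensional vector space, almost all zero. Its \textbf{dimension} is $k=\sum\dim G_a$. A level $a$ is \textbf{simple} if $\dim G_a=1$, and \textbf{double} if $\dim G_a=2$. Put
$$\Sigma(G)=\sum_aa\dim G_a,\qquad\kappa(G)=\#\{\text{double levels}\}+\cx(G_a:a\text{ simple}),$$
$$\psi(G)=2\Sigma(G)-\kappa(G).$$
Let $E$ be a rank two bundle on a smooth projective pointed curve $(C,p)$, and let $V\subset H^0(C\setminus p,E)$ have dimension $k$. The \textbf{corrected weight} of $(E,V)$ is
$$\Psi(E,V)=\psi(\gr_pV)+\frac{k(k+3)}2-k\,\chi(E).$$
\end{defn}

The corrected weight is unchanged if $E$ is replaced by $E(p)$. Our goal is the following statement.

\begin{thm}\label{weight}
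Let $(C,p)$ be a very general pointed curve of genus $g\ge1$. Then $\Psi(E,V)\le8g-4$ for every semi-stable rank two bundle $E$ and every finite-dimensional $V\subset H^0(C\setminus p,E)$.
\end{thm}

We first compare $\Psi$ with the usual ramification weight. Fix a line $\ell\subset E|_p$. For a section $u$ of order $a$, put $\ord_\ell(u)=2a+1$ if the leading line of $u$ is $\ell$, and $\ord_\ell(u)=2a$ otherwise. This defines a decreasing filtration of $V$ whose graded pieces have dimension at most one. So $\ord_\ell$ takes exactly $k$ values on $V\setminus0$. Let $\sigma_\ell(V)$ be their sum.

\begin{lem}\label{compare}
Let $G=\gr_pV$. Let $f$ be the number of double levels, and $n_\ell$ the number of levels with $G_a=\ell$. Then $\sigma_\ell(V)=2\Sigma(G)+f+n_\ell$, and
\begin{equation}\label{psi}
\Psi(E,V)=2\Sigma(G)+f+\binom{k+1}2-k\chi(E)+\sum_\ell\max(n_\ell-2,0).
\end{equation}
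Consequently, for every $\ell$,
$$\sigma_\ell(V)+\binom{k+1}2-k\chi(E)\le\Psi(E,V)+\min(n_\ell,2).$$
\end{lem}
\begin{proof}
A double level $a$ contributes the values $2a$ and $2a+1$. A simple level contributes $2a+1$ if $G_a=\ell$, and $2a$ otherwise. Equation \eqref{psi} follows from $k=2f+\sum n_\ell$.
\end{proof}

Next we describe how $\kappa$ changes when sections are deleted.

\begin{lem}\label{delete}
Let $(u_j)_{j=1}^k$ be a basis of $V$ adapted to the order at $p$, and let $J\subset\{1,\dots,k\}$. Let $G$ and $G_J$ be the profiles of $V$ and of $\langle u_j:j\in J\rangle$. Then
$$\kappa(G_J)\le\kappa(G)\le\kappa(G_J)+k-|J|.$$
Over a valued field, the same inequalities hold for the reductions $\ol G$ and $\ol{G_J}$.
\end{lem}
\begin{proof}
Adding one $u_j$ either creates a simple level, which raises $\cx$ by $0$ or $1$, or makes a simple level double, which raises the number of double levels by $1$ and lowers $\cx$ by $0$ or $1$.
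\end{proof}

Finally, $\psi$ can only increase under specialization. Write $N_a(G)=\sum_{b\ge a}\dim G_b$.

\begin{defn}
For profiles of the same dimension in the same space, we write $G\preceq G'$ if $N_a(G)\le N_a(G')$ for all $a$, and $G_a=G'_a$ whenever equality holds at both $a$ and $a+1$.
\end{defn}

\begin{lem}\label{mono}
If $G\preceq G'$, then $\psi(G)\le\psi(G')$. Over a valued field, $\psi(G)\le\psi(\ol G)$, and $G\preceq G'$ implies $\ol G\preceq\ol{G'}$.
\end{lem}
\begin{proof}
Put $\delta=\Sigma(G')-\Sigma(G)=\sum_a(N_a(G')-N_a(G))$. At most $\delta$ of the inequalities are strict, so $G$ and $G'$ differ in at most $2\delta$ levels. Each of these levels adds at most one to $\kappa(G')$. Hence $\kappa(G')\le\kappa(G)+2\delta$. The other claims are clear from the definitions.
\end{proof}

\begin{lem}\label{special}
Consider a family of curves over a complete discrete valuation ring $R$, a smooth component $Z$ of its special fiber, and a section $p$ through a point $p_0\in Z$ at which the family is smooth. Let $\cE$ be a rank two bundle near $p_0$. Let $V$ be a finite-dimensional space of sections over the generic fiber, regular away from $p$, and let $V_Z$ be its limit on $Z$. Then
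$$\ol{\gr_pV}\preceq\gr_{p_0}V_Z,$$
where the reduction is taken with respect to a basis of $\cE|_p$.
\end{lem}
\begin{proof}
Let $V_R\subset V$ be the lattice of sections which are regular at the generic point of $Z$, so that $V_Z$ is its reduction. The Laurent expansions along $p$ of these sections have coefficients in $R$. Those of order at least $a$ form a direct summand of $V_R$, whose reduction has order at least $a$ at $p_0$. This gives the inequalities. If equality holds at $a$, then $(\gr_{p_0}V_Z)_a\subset\ol{(\gr_pV)_a}$. If it also holds at $a+1$, the two spaces have the same dimension.
\end{proof}

\section{Limit Linear Series at the Node}
Return to Situation \ref{sit}, with a model and a frame as in Proposition \ref{limit}. Let $p$ be a section of $\cC$ meeting the special fiber at $P\in X\setminus Q$, and let $V\subset H^0(C\setminus p,E)$ have dimension $k$. The two lattices of the model cut out two $F[[t]]$-lattices in $V$. Their reductions are $k$-dimensional spaces
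$$V_X\subset H^0(X\setminus\{P,Q\},E_X),\qquad V_Y\subset H^0(Y\setminus Q,E_Y).$$

In cases (A) and (B), we identify $E_X|_Q$ with $E_Y|_Q$ by means of the frame.

In case (C), let $\ell_X=\langle e_2\rangle\subset E_X|_Q$ and $\ell_Y=\langle t^{-m_1}e_1\rangle\subset E_Y|_Q$. For $u\in V_X$ of pole order $b$ at $Q$, put $\pol(u)=2b$ if the leading line of $u$ is $\ell_X$, and $\pol(u)=2b+1$ otherwise. This defines an increasing filtration of $V_X$ with $k$ distinct jumps. Let $\pi(V_X)$ be their sum.

The next lemma is the form that the Eisenbud--Harris compatibility condition takes here.

\begin{lem}\label{node}
In cases (A) and (B), $\gr^QV_X\preceq\gr_QV_Y$. In case (C), $\pi(V_X)\le\sigma_{\ell_Y}(V_Y)$. In all cases, the pole orders of $V_X$ at $Q$ are at most $\frac12\deg E_Y$.
\end{lem}
\begin{proof}
Expand a non-zero $s\in V$ at the node as $\sum c_{i,b}\,w^be_i$, with $b\in\ZZ$ and $c_{i,b}\in F((t))$. After scaling by suitable powers of $t$, it has non-zero limits $s_X\in V_X$ and $s_Y\in V_Y$. The terms which survive in $s_X$ are those minimizing $\ord_t(c_{i,b})+nb$; such a term has pole order $b$ at $Q$. The terms which survive in $s_Y$ are those minimizing $\ord_t(c_{i,b})+m_i$; such a term has order $b$ at $Q$.

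The difference of these two expressions is $\theta(i,b)=nb-m_i$. Therefore, if $(i,b)$ survives in $s_X$ and $(i',b')$ survives in $s_Y$, then $\theta(i,b)\le\theta(i',b')$. If equality holds, the terms with this value of $\theta$ have the same coefficients in $s_X$ and in $s_Y$.

By the theory of elementary divisors, $V$ has a basis $(s_j)$ such that $(s_{j,X})$ and $(s_{j,Y})$ are bases of $V_X$ and $V_Y$. Let $b_j$ be the pole order of $s_{j,X}$, and $b'_j$ the order of $s_{j,Y}$. Since $|m_1-m_2|<n$, we have $b_j\le b_j'$. Since $E_Y$ is semi-stable, $b'_j\le\frac12\deg E_Y$. This proves the last claim.

In cases (A) and (B), the leading lines of $s_{j,X}$ and $s_{j,Y}$ agree whenever $b_j=b'_j$. Moreover,
$$N_b(\gr^QV_X)\le\#\{j:b_j\ge b\}\le\#\{j:b'_j\ge b\}\le N_b(\gr_QV_Y).$$
Suppose equality holds throughout at $b$ and at $b+1$. Then $b_j=b$ if and only if $b'_j=b$, and the leading lines for these $j$ span level $b$ of both profiles. This proves the first claim.

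In case (C) we have $\theta(2,b)<\theta(1,b)<\theta(2,b+1)$. Hence $\pol(s_{j,X})\le\ord_{\ell_Y}(s_{j,Y})$, and
\[
\pi(V_X)\le\sum_j\pol(s_{j,X})\le\sum_j\ord_{\ell_Y}(s_{j,Y})\le\sigma_{\ell_Y}(V_Y).\qedhere
\]
\end{proof}

\section{Leading Lines over a Tate Curve}
We now choose the elliptic component.

\begin{si}\label{tate}
Fix an integer $\Lambda\ge1$ and put $M=4\Lambda+4$. Let $F$ be an algebraic closure of $\Bbbk((q))$, with valuation $v$ normalized by $v(q)=1$. Let $X$ be the Tate curve with $X(F)=F^*/q^{M\ZZ}$, and let $P,Q$ be the classes of $1,q$. We identify $\Pic^0X$ with $X$ using the origin $P$, and put $\tau=\cO_X(Q-P)$, which corresponds to $q$.
\end{si}

The line bundles $\tau^a$ with $|a|\le\Lambda$ are distinct. A section of $E\ot\tau^a$ is a section of $E$ over $X\setminus\{P,Q\}$ with order at least $a$ at $P$ and pole order at most $a$ at $Q$.

\begin{lem}\label{coord}
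Let $\Pic^0X\to\PP^1$ be a map of degree two, and let $\zeta\in\Pic^0X$. There is a coordinate on $\PP^1$ whose pull-back $x$ is finite and non-zero at $\zeta$, at $\zeta\tau^{-1}$ and at all $\tau^a$ with $|a|\le\Lambda$, and for which the numbers $x_a=x(\tau^a)$, $|a|\le\Lambda$, satisfy:
\begin{enumerate}
\item $v(x_a)$ takes each value at most twice.
\item Suppose $v(x(\zeta))=v(x(\zeta\tau^{-1}))=r$. Then either $v(x_a)>r$ for all but at most two $a$, or $v(x_a)<r$ for all $a$.
\end{enumerate}
\end{lem}
\begin{proof}
The fibers of the map are the pairs $\{u,c^2/u\}$ for some $c\in F^*$, which we may choose with $|v(c)|\le M/4$. So one coordinate pulls back to $\wp(u/c)$, where
$$\wp(u)=\sum_{j\in\ZZ}\frac{q^{Mj}u}{(1-q^{Mj}u)^2}-2\sum_{j\ge1}\frac{jq^{Mj}}{1-q^{Mj}}$$
is Tate's function (\cite[Theorem V.3.1]{Sil}). Let $\nu(u)\in[0,M/2]$ be the distance from $v(u/c)$ to $M\ZZ$. The series shows that $v(\wp(u/c))$ equals $\nu(u)$ if $0<\nu(u)<M/2$, is at most $0$ if $\nu(u)=0$, and is at least $M/2$ if $\nu(u)=M/2$.

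Take $x(u)=(\wp(u/c)+\epsilon)/(1+\epsilon\wp(u/c))$, with $\epsilon\ne0$ and $v(\epsilon)$ large. On the finitely many points in question, $x$ is finite and non-zero, and $\nu(u)<\nu(u')$ implies $v(x(u))<v(x(u'))$.

For $|a|\le\Lambda$ we have $\nu(\tau^a)=|a-v(c)|\le M/2-1$, which gives (1). Under the hypothesis of (2), $\nu(\zeta)=\nu(\zeta\tau^{-1})$, so this number is $\frac12$ or $\frac{M-1}2$. In the first case $\nu(\tau^a)>\nu(\zeta)$ for all but at most two $a$. In the second, $\nu(\tau^a)<\nu(\zeta)$ for all $a$.
\end{proof}

Maps of degree two arise from bundles of both parities.

\begin{lem}\label{odd}
Let $E$ be a stable rank two bundle of degree one on $X$, and let $o\in X$. For $\xi\in\Pic^0X$, the space $H^0(E\ot\xi)$ is spanned by a nowhere vanishing section. Sending $\xi$ to the line spanned by this section at $o$ is a map $\Pic^0X\to\PP(E|_o)$ of degree two.
\end{lem}
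\begin{proof}
The first claim follows from stability and Riemann--Roch. Normalize the Poincar\'e bundle at $o$. By Grothendieck--Riemann--Roch, the spaces $H^0(E\ot\xi)$ form a line bundle of degree $-2$ on $\Pic^0X$. Evaluation at $o$ makes it a sub-bundle of $E|_o\ot\cO$.
\end{proof}

For the rest of this section, $E$ is a semi-stable rank two bundle of degree zero on $X$ which is not of the form $L\oplus L$. By \cite{At}, it is either $\zeta_1^{-1}\oplus\zeta_2^{-1}$ with $\zeta_1\ne\zeta_2$, or the non-split self-extension of some $\zeta_1^{-1}$, where $\zeta_i\in\Pic^0X$. Let $\Theta$ be the set of the $\zeta_i$. Then $h^0(E\ot\xi)$ is $1$ for $\xi\in\Theta$, and $0$ otherwise.

We call the fibers of the degree zero line sub-bundles of $E$ the \textbf{axes}. Let $\eta$ be a non-scalar endomorphism of $E$. In each fiber, its eigenlines are the axes. Fix an identification $E|_P\cong E|_Q$ commuting with $\eta$.

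For $\xi\in\Pic^0X$, the two-dimensional space $W_\xi=H^0(E\ot\xi(Q))$ has evaluation maps $\ev_P$ and $\ev_Q$ to this fiber. They are defined up to scalars and commute with $\eta$. Their kernels are $H^0(E\ot\xi\tau)$ and $H^0(E\ot\xi)$ respectively. When $\xi\tau\notin\Theta$, put
$$T(\xi)=\ev_Q\circ\ev_P^{-1}.$$
This is a non-zero element of the two-dimensional algebra $F[\eta]$, up to a scalar. It carries leading lines at $P$ to leading lines at $Q$. The following lemma is closely related to \cite[Lemma 4.2]{Zh}, which finds the pairs of sections of a split bundle that have the same leading lines at both points.

\begin{lem}\label{transfer}
$T$ extends to a map $\Pic^0X\to\PP(F[\eta])$ of degree two. For any $\zeta\in\Theta$, the singular elements of $\PP(F[\eta])$ are $T(\zeta)$ and $T(\zeta\tau^{-1})$.
\end{lem}
\begin{proof}
For the line bundle $\zeta_i^{-1}$, the map $\ev_Q$ has a simple zero at $\xi=\zeta_i$, the map $\ev_P$ has a simple zero at $\xi=\zeta_i\tau^{-1}$, and there are no other zeros.

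In the split case, $T$ is therefore diagonal, and the ratio of its entries has divisor
$$(\zeta_1)+(\zeta_2\tau^{-1})-(\zeta_2)-(\zeta_1\tau^{-1}).$$
No cancellation occurs, and the claims follow.

In the non-split case, take $\eta$ nilpotent. The spaces $W_\xi$ and the fiber are free $F[\eta]$-modules of rank one. Locally in $\xi$ we can write $\ev_P=\alpha_P+\beta_P\eta$ and $\ev_Q=\alpha_Q+\beta_Q\eta$, where $\alpha_P,\alpha_Q$ are the evaluation maps for $\zeta_1^{-1}$. Thus $T=1+h\eta$ up to a scalar, where $h=\beta_Q/\alpha_Q-\beta_P/\alpha_P$ has at most simple poles at $\zeta_1$ and $\zeta_1\tau^{-1}$, and no others. It has a pole at $\zeta_1$, because $T(\zeta_1)$ is singular. As $X$ is not rational, it has both poles.
\end{proof}

We come to the main estimate. Fix an \emph{arbitrary} basis of $E|_Q$ over $F$. For a vector or a matrix, let $v$ denote the least valuation of an entry. After adding a scalar to $\eta$ and rescaling, we may assume that $\eta$ is integral with non-scalar reduction. Let $\Phi$ be the set of eigenlines of this reduction. It has one or two elements, and it contains the reductions of the axes.

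\begin{prop}\label{key}
Let $I$ be a set of integers $a$ with $|a|<\Lambda$ and $\tau^a,\tau^{a+1}\notin\Theta$. Let $(y_a)_{a\in I}$ be lines in $E|_P$, and put $\ell_a=\ol{T(\tau^a)y_a}$. Then
$$2|\Phi|+\cx(\ell_a:\ell_a\notin\Phi)\le\cx(y_a)+8.$$
If $\tau^u\in\Theta$ for some integer $u$ with $|u|<\Lambda$, the same holds with $6$ in place of $8$.
\end{prop}
\begin{proof}
Choose $\zeta\in\Theta$, taking $\zeta=\tau^u$ in the last case. Apply Lemma \ref{coord} to $T$ and $\zeta$, and write $T=A+xB$ with $A,B\in F[\eta]$. By Lemma \ref{transfer}, $A$ and $B$ are invertible, and $B^{-1}A$ has eigenvalues $-x(\zeta)$ and $-x(\zeta\tau^{-1})$.

For a vector $y\ne0$, put $r(y)=v(Ay)-v(By)$. Then
\begin{equation}\label{sides}
\ol{(A+x_aB)y}=\begin{cases}\ol{Ay}&\text{if }v(x_a)>r(y),\\ \ol{By}&\text{if }v(x_a)<r(y).\end{cases}
\end{equation}
Put $r_A=-v(A^{-1}B)$ and $r_B=v(B^{-1}A)$. If $y'$ is a primitive vector with $\ol{y'}\notin\Phi$, then $y'$ and $\eta y'$ have independent reductions, so $v(Dy')=v(D)$ for every $D\in F[\eta]$. Since $F[\eta]$ is commutative, it follows that
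\begin{equation}\label{thresholds}
\ol{Ay}\notin\Phi\ \Longrightarrow\ r(y)=r_A,\qquad\qquad\ol{By}\notin\Phi\ \Longrightarrow\ r(y)=r_B.
\end{equation}

We shall find a small set $Z\subset I$ with the following property:
\begin{itemize}
\item[$(*)$] For each line $y$, the indices $a\in I\setminus Z$ with $y_a=y$ and $\ell_a\notin\Phi$ either number at most two, or all have the same $\ell_a$.
\end{itemize}
By subadditivity, $(*)$ implies $\cx(\ell_a:\ell_a\notin\Phi)\le\cx(y_a)+|Z|$. If $\ol{Ay}$ and $\ol{By}$ both lie in $\Phi$, then the condition in $(*)$ holds for $y$ whatever $Z$ is, by \eqref{sides} and Lemma \ref{coord}(1).

\textbf{Case 1:} no $y$ has both $\ol{Ay}$ and $\ol{By}$ outside $\Phi$. Let $Z$ be the set of $a\in I$ with $v(x_a)\in\{r_A,r_B\}$. Then $|Z|\le4$, and $(*)$ follows from \eqref{sides} and \eqref{thresholds}. This gives the bound $8$, and the bound $6$ if $|\Phi|=1$.

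Suppose $|\Phi|=2$ and $\zeta=\tau^u$. Then $\eta$ is diagonalizable over the valuation ring, so $v(D)$ is the least valuation of an eigenvalue of $D$, for every $D\in F[\eta]$. Hence $\{r_A,r_B\}=\{v(x_u),v(x_{u-1})\}$. At most four integers $a$ with $|a|\le\Lambda$ have $v(x_a)$ in this set. Two of them are $u$ and $u-1$, which are not in $I$. So $|Z|\le2$, and we get the bound $6$.

\textbf{Case 2:} some $y$ has both $\ol{Ay}$ and $\ol{By}$ outside $\Phi$. By \eqref{thresholds}, $r_A=r_B=:r$. Then a scalar multiple of $B^{-1}A$ is integral with integral inverse, and both eigenvalues of $B^{-1}A$ have valuation $r$. By Lemma \ref{coord}(2), outside a set $Z$ with $|Z|\le2$, all the $v(x_a)$ lie strictly on the same side of $r$. Again $(*)$ follows from \eqref{sides} and \eqref{thresholds}, and we get the bound $6$.
\end{proof}

\section{The Induction Argument}
\subsection{Crossing the Elliptic Component}
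We remain in Situation \ref{tate}. In this subsection, $E$ is a semi-stable rank two bundle of degree $0$ or $1$ on $X$, and $V\subset H^0(X\setminus\{P,Q\},E)$ has dimension $k$. We assume that all orders at $P$ and all pole orders at $Q$ of elements of $V$ have absolute value less than $\Lambda$. Put
$$G=\gr_PV,\qquad H=\gr^QV,$$
and let $\ol H$ be the reduction of $H$ with respect to an arbitrary basis of $E|_Q$.

Choose a basis $(u_j)$ of $V$ adapted to the filtrations at both $P$ and $Q$. Let $a_j$ be the order of $u_j$ at $P$, and $b_j$ its pole order at $Q$. Let $y_j$ and $y'_j$ be its leading lines at $P$ and $Q$. By semi-stability, $b_j\ge a_j$. There is one estimate for each case of Proposition \ref{limit}.

\begin{prop}\label{caseA}
If $\deg E=0$, then $\psi(\ol H)\ge\psi(G)+2k-8$.
\end{prop}
\begin{proof}
We must show that
$$\kappa(\ol H)-\kappa(G)\le8+2\sum_j(b_j-a_j-1).$$
By Lemma \ref{delete}, we may delete the $u_j$ with $b_j\ge a_j+2$. Then each $j$ is either \emph{special}, meaning $b_j=a_j$, or \emph{ordinary}, meaning $b_j=a_j+1$. In both cases $u_j\in W_{\tau^{a_j}}$. Let $s$ be the number of special indices. Then $s\le\sum_{|a|<\Lambda}h^0(E\ot\tau^a)\le2$, and we must show that $\kappa(\ol H)-\kappa(G)\le8-2s$.

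Suppose first that $E=L\oplus L$. Each $u_j$ is a constant vector times the section of the degree one line bundle $L\ot\tau^{a_j}(Q)$. Hence $y_j=y'_j$, and $a_i=a_j$ if and only if $b_i=b_j$. So $\kappa(\ol H)\le\kappa(H)=\kappa(G)$, which suffices.

Now suppose that $E$ is not of this form. Call $j$ \emph{axial} if $\tau^{b_j}\in\Theta$. Special indices are axial. We make three observations.

(i) If $j$ is axial, then $y_j$ is an axis. Indeed, a special $u_j$ lies in a degree zero line sub-bundle, so that $y_j$ and $y'_j$ are both axes. If $j$ is ordinary and axial, then $\ev_P$ has rank one on $W_{\tau^{a_j}}$, and its image is $\eta$-invariant.

(ii) Distinct axial indices have distinct $a_j$. An ordinary axial index is alone in its level of $G$, again because $\ev_P$ has rank one. Two special indices cannot share a level, because $h^0(E\ot\tau^a)\le1$.

(iii) Each axis is $y_j$ for at most two axial $j$. By (ii), each $b$ with $\tau^b\in\Theta$ is the pole order of at most one special and one ordinary index. In the non-split case there is at most one such $b$. In the split case there are at most two. If $\tau^b=\zeta_1$, then the special section lies in $\zeta_1^{-1}$, while $\ev_P$ kills the part of $W_{\tau^{b-1}}$ coming from $\zeta_1^{-1}$. So the two indices give different axes, and likewise for $\zeta_2$.

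A non-axial index $j$ is ordinary, and $y_j'=T(\tau^{a_j})y_j$. Let $f$ be the number of levels of $G$ containing two non-axial indices. It is also the number of such levels of $H$. Among the remaining non-axial indices, let $J$ consist of those for which $y'_j$ is not an axis.

For $j\in J$, the line $y_j$ is not an axis, since $T$ commutes with $\eta$. Also $\tau^{a_j}\notin\Theta$, since a singular $T$ has an axis as its image. Thus $j$ shares its level of $G$ neither with a special index nor, by the proof of (ii), with an ordinary axial one, and this level is simple. By (i)--(iii), each axial index contributes a further $1$ to $\kappa(G)$, whether its level is double or simple. Therefore
$$\kappa(G)\ge f+\cx(y_j:j\in J)+\#\{\text{axial indices}\}.$$

A non-zero level of $H$ consists entirely of axial indices or entirely of non-axial ones. A level of the first kind which contains no ordinary index is simple, and its line is an axis. Since axes reduce into $\Phi$,
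$$\kappa(\ol H)\le f+2|\Phi|+\cx(\ol{y'_j}:j\in J,\ \ol{y'_j}\notin\Phi)+\#\{\text{ordinary axial indices}\}.$$
Apply Proposition \ref{key} with $I=\{a_j:j\in J\}$. If $s=0$, we get $\kappa(\ol H)-\kappa(G)\le8$. If $s\ge1$, we get $\kappa(\ol H)-\kappa(G)\le6-s\le8-2s$.
\end{proof}

\begin{prop}\label{caseB}
If $\deg E=1$, then $\psi(\ol H)\ge\psi(G)+k-6$.
\end{prop}
\begin{proof}
Let $S$ be the set of $j$ with $b_j=a_j$. Then
$$2\Sigma(H)-2\Sigma(G)\ge2(k-|S|).$$
For $j\in S$, the section $u_j$ spans $H^0(E\ot\tau^{a_j})$, so these $a_j$ are distinct. By Lemma \ref{odd} at $P$, no line occurs more than twice among the $y_j$ with $j\in S$. Hence $\kappa(G)\ge\kappa(G_S)=|S|$.

By Lemma \ref{odd} at $Q$ and Lemma \ref{coord}, there are vectors $\alpha,\beta$ such that $y'_j=\langle\alpha+x_{a_j}\beta\rangle$ for $j\in S$. This line reduces to $\ol\alpha$ or $\ol\beta$ unless $v(x_{a_j})=v(\alpha)-v(\beta)$, which happens at most twice. So $\kappa(\ol{H_S})\le6$, and $\kappa(\ol H)\le6+k-|S|$ by Lemma \ref{delete}. The three inequalities give the claim.
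\end{proof}

\begin{prop}\label{caseC}
Suppose $\deg E=0$. Let $\ell_X\subset E|_Q$ be a line which is not the fiber of a degree zero line sub-bundle, and define $\pol$ and $\pi(V)$ as in Section 5. Then $\pi(V)\ge\psi(G)+3k-4$.
\end{prop}
\begin{proof}
Let $E^+\subset E(Q)$ be the sheaf of sections whose polar part at $Q$ lies in $\ell_X$. It has degree one. It is stable, since a line sub-bundle of positive degree would meet $E$ in a degree zero line sub-bundle with fiber $\ell_X$.

Choose $(u_j)$ adapted to the order at $P$ and to $\pol$, so that $\pi(V)=\sum\pol(u_j)$. If $b_j=a_j$, then $u_j$ lies in a degree zero line sub-bundle, so $y'_j\ne\ell_X$ and $\pol(u_j)=2a_j+1$. This happens for at most two $j$.

Let $S$ be the set of $j$ with $\pol(u_j)=2a_j+2$. For $j\in S$, the section $u_j$ spans $H^0(E^+\ot\tau^{a_j})$. As in the previous proof, Lemma \ref{odd} gives $\kappa(G)\ge|S|$. All other $j$ have $\pol(u_j)\ge2a_j+3$. Hence
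\[
\pi(V)\ge2\Sigma(G)+3k-4-|S|\ge\psi(G)+3k-4.\qedhere
\]
\end{proof}

\subsection{The Induction Step}
\begin{prop}\label{step}
Let $g\ge2$. If Theorem \ref{weight} holds in genus $g-1$, then it holds in genus $g$.
\end{prop}
\begin{proof}
For $N\ge0$, let $Z_N\subset\cM_{g,1}$ be the set of $(C,p)$ which carry a semi-stable rank two bundle $E$ with $\chi(E)\in\{0,1\}$, and a subspace $V\subset H^0(E(Np))$ with $\Psi(E,V)>8g-4$. These pairs form a bounded family and $\Psi$ is a constructible function on it, so $Z_N$ is constructible. After twisting by a multiple of $p$, every counterexample to the theorem is of this form. It therefore suffices to show that no $Z_N$ is dense. Suppose that $Z_N$ contains a dense open set $U$.

\textbf{Step 1: splitting off a Tate curve.} Let $(Y_0,Q)$ be a pointed curve of genus $g-1$ over $\Bbbk$ for which Theorem \ref{weight} holds. Take $F$ and $(X,P,Q)$ as in Situation \ref{tate}, with $\Lambda=\max(N,g)+1$. Glue $X$ to $Y=Y_0\ot_\Bbbk F$ at $Q$. The stable pointed curve $(X\cup Y,P)$ has a smoothing over $F[[t]]$ whose generic fiber $(C,p)$ lies in $U$. After a finite base change, $C$ carries a pair $(E,V)$ as above. Put $k=\dim V$ and $\chi=\chi(E)$.

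Choose a model and a frame as in Proposition \ref{limit}, and put $G=\gr_PV_X$ and $H=\gr^QV_X$. By Lemmas \ref{special} and \ref{mono},
\begin{equation}\label{outer}
\Psi(E,V)\le\psi(G)+\frac{k(k+3)}2-k\chi.
\end{equation}
We have $\deg E_Y\le\deg E\le2g-1$. By Lemma \ref{node}, an element of $V_X$ with order $a$ at $P$ and pole order $b$ at $Q$ thus satisfies $-N\le a\le b\le g-1$. So the estimates of the previous subsection apply to $(E_X,V_X)$.

\textbf{Step 2: degenerating the Tate curve.} The pair $(E_Y,V_Y)$ is defined over a finite extension of $\Bbbk((q))$. Its valuation ring $R$ is a complete discrete valuation ring with residue field $\Bbbk$. By Langton's theorem (\cite{Lt}), $E_Y$ extends to a bundle on $Y_0\times\spec R$ whose special fiber $E'$ is semi-stable. Let $V'\subset H^0(Y_0\setminus Q,E')$ be the limit of $V_Y$. By the choice of $Y_0$,
$$\Psi(E',V')\le8g-12.$$
Take a basis of the extended bundle along $Q\times\spec R$, and use it to reduce subspaces of $E_Y|_Q$. By Lemmas \ref{special} and \ref{frames},
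\begin{equation}\label{inner}
\ol{\gr_QV_Y}\preceq\gr_QV',\qquad\chi(E')=\chi+2-\deg E_X.
\end{equation}

\textbf{Step 3: comparison.} In cases (A) and (B), our basis is also a basis of $E_X|_Q$. Lemmas \ref{node} and \ref{mono}, together with \eqref{inner}, give $\psi(\gr_QV')\ge\psi(\ol H)$. By Propositions \ref{caseA} and \ref{caseB},
$$\psi(\ol H)\ge\psi(G)+(2-\deg E_X)k-8.$$
With \eqref{outer} and \eqref{inner}, this yields $\Psi(E',V')\ge\Psi(E,V)-8$.

In case (C), Lemma \ref{mono} and \eqref{inner} give $\Psi(E',V')\ge\Psi(E_Y,V_Y)$. By Lemma \ref{compare}, Lemma \ref{node}, Proposition \ref{caseC} and \eqref{outer},
\begin{align*}
\Psi(E_Y,V_Y)&\ge\pi(V_X)+\binom{k+1}2-k(\chi+2)-2\\
&\ge\psi(G)+\frac{k(k+3)}2-k\chi-6\ \ge\ \Psi(E,V)-6.
\end{align*}
In every case $\Psi(E,V)\le8g-4$, a contradiction.
\end{proof}

\begin{rem}
It is essential in Step 2 that $X$ degenerates while $Y_0$ stays fixed. In rank one, it is enough that the two nodes on each component of a chain of elliptic curves differ by a non-torsion point. In rank two this is not enough. The du Val curves of \cite{ABFS} specialize to chains of this kind, made of copies of a single elliptic curve. They are also limits of hyperplane sections of K3 surfaces, so they carry semi-stable bundles of degree $2g-2$ with $\lfloor g/2\rfloor+2$ sections. For large $g$, these violate the inequality of Theorem \ref{main}.
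\end{rem}

\section{Conclusion}
\subsection{The Base Case}
\begin{prop}\label{base}
Theorem \ref{weight} holds for every pointed curve of genus one.
\end{prop}
\begin{proof}
We may assume $\chi=\chi(E)\in\{0,1\}$. Let $G=\gr_pV$ and $N_a=N_a(G)$. Summing level by level, we can rewrite \eqref{psi} as
$$\Psi(E,V)=\sum_a(2a+N_a-\chi)\dim G_a+\sum_\ell\max(n_\ell-2,0).$$
By semi-stability and Riemann--Roch, $N_a=0$ for $a\ge1$, and $N_a\le\chi-2a$ for $a\le-1$. So the level $0$ contributes at most $4$ to the first sum, and the negative levels contribute at most $0$.

A simple level $a\le-2$ has $N_a=N_{a+1}+1\le\chi-2a-1$, so it contributes at most $-1$. There are at most two other simple levels, so the second sum is at most the number of simple levels $a\le-2$. Hence $\Psi(E,V)\le4$.
\end{proof}

\subsection{Proof of the Main Results}
Propositions \ref{base} and \ref{step} prove Theorem \ref{weight}.

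\begin{proof}[Proof of Theorems \ref{pointed} and \ref{main}]
By \eqref{psi}, the left hand side in Theorem \ref{pointed} is at most $\Psi(E,V)$. So the inequality holds on a very general pointed curve. For fixed $d$, the locus where it fails is constructible, so it holds on a general one.

If $E$ is semi-stable and $h^0(E)h^1(E)\ne0$, then $0\le\deg E\le4g-4$. Thus only finitely many degrees matter for Theorem \ref{main}. Apply Theorem \ref{pointed} to $V=H^0(E)$ at a general point. For a general line $\ell$, the number $2\sum a_j+f=\sigma_\ell(V)$ is a sum of $k$ distinct non-negative integers. Therefore
\[
8g-4\ge\binom k2+\binom{k+1}2-k\chi(E)=h^0(E)\,h^1(E).\qedhere
\]
\end{proof}

\subsection{Multiplication Maps}
For a line bundle $L$ and an effective divisor $D$, let $c_L(D)=h^0(L)-h^0(L(-D))$ be the number of conditions that $D$ imposes on $L$. The passage from multiplication maps to extensions below is that of Green and Lazarsfeld (\cite{GL}).

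\begin{cor}\label{mult}
Let $C$ be a general curve of genus $g$. Let $L_1,L_2$ be any line bundles on $C$ such that $\deg L_1+\deg L_2\ge2g-2$ and
$$\big(h^0(L_1)+h^1(L_2)\big)\big(h^0(L_2)+h^1(L_1)\big)>8g-4.$$
Then $H^0(L_1)\ot H^0(L_2)\to H^0(L_1\ot L_2)$ is surjective, unless there is an effective divisor $D$ with
$$0<2\deg D<\deg L_1+\deg L_2-2g+2\qquad\text{and}\qquad c_{L_1}(D)+c_{L_2}(D)\le\deg D.$$
\end{cor}
\begin{proof}
A non-zero functional on the cokernel is an element of $\Ext^1(L_1,\omega_C\ot L_2^{-1})$. It gives a non-split extension
$$0\to\omega_C\ot L_2^{-1}\to E\to L_1\to0$$
with zero coboundary map. So $h^0(E)=h^0(L_1)+h^1(L_2)$ and $h^1(E)=h^0(L_2)+h^1(L_1)$. By Theorem \ref{main}, $E$ is unstable.

By the assumption on degrees, a destabilizing line sub-bundle maps non-trivially to $L_1$. So it is $L_1(-D)$ for an effective divisor $D$ with $2\deg D<\deg L_1+\deg L_2-2g+2$, and $D\ne0$ since the extension does not split. Finally,
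\begin{align*}
h^0(E)&\le h^0(L_1(-D))+h^0(\omega_C\ot L_2^{-1}(D))\\
&=h^0(E)+\deg D-c_{L_1}(D)-c_{L_2}(D).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Corollary \ref{pencils}]
We use the classical inequality $h^0h^1\le g$ for line bundles (\cite{GH}; see \cite{Os2} for arbitrary characteristic). The bundles $L_i=\omega_C\ot A_i^{-1}$ have degree $3a-2$, with $h^0(L_i)=a$ and $h^1(L_i)=2$. For $a\ge13$ we have $(a+2)^2>16a+4=8g-4$, so Corollary \ref{mult} applies.

If the map is not surjective, we get a divisor $D$ of degree $e$ with $1\le e\le a-3$, such that $c=c_{L_i}(D)\le e/2$ for some $i$. Then
$$h^0(A_i(D))\,h^1(A_i(D))=(2+e-c)(a-c).$$
If $c=0$, this is at least $3a$. If $c\ge1$, it is at least $2a+c(a-2-c)\ge2a+2$. In both cases it exceeds $g$, a contradiction.
\end{proof}

\end{document}
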